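\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\centerline{\LARGE\bf Discontinuity of the topological entropy}
\medskip
\centerline{\LARGE\bf of Sinai billiards}
\vskip .3in
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract:} We show that the topological entropy of a finite horizon Sinai billiard is not a continuous function of the table, either for the collision map or for the flow. The jumps can be arbitrarily large, even with circular scatterers, and for the flow they persist in open sets of one-parameter families. We also give a formula for their size.

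\section{Introduction and statement of the results}

Consider a particle moving at unit speed in the plane and reflecting elastically on a periodic array of convex obstacles. Sinai proved in 1970 ([S]) that this system is hyperbolic and ergodic. It resembles the geodesic flow of a negatively curved surface, except that it has singularities, caused by trajectories tangent to an obstacle.

\head{Definition 1:} A {\it table} is a $\Z^2$-periodic family of disjoint compact convex sets in $\R^2$ (the {\it scatterers}), finite modulo $\Z^2$, with $C^3$ boundaries of positive curvature. We always require {\it finite horizon}: every line meets the interior of a scatterer. Two tables are close if their scatterers have $C^3$-close boundaries.

\medskip
A {\it contact} of a trajectory with a scatterer is a {\it graze} if it is tangential, and a {\it bounce} otherwise. Identifying incoming and outgoing vectors and working modulo $\Z^2$, the motion becomes a continuous flow on a compact space. The {\it billiard map} $T\colon M\to M$ sends the position and outgoing velocity at one contact to those at the next.

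\head{Definition 2:} For a table $Q$, we write $h(Q)$ for the topological entropy of the flow, and
$$h_*(Q)=\lim_{n\to\infty}\frac1n\log\#{\cal M}_n$$
for that of the map. Here ${\cal M}_n$ is the set of connected components of the set of $x\in M$ such that none of $x,Tx,\dots,T^nx$ is a graze.

\medskip
The topological entropy of these billiards was studied by Chernov ([C]) and by Burago, Ferleger and Kononenko ([BFK]). The above definition of $h_*$ is due to Baladi and Demers ([BD]), who constructed a measure of maximal entropy under a condition of sparse recurrence to the singularities. With Carrand ([BCD]) they obtained an analogous result for the flow.

It is natural to ask whether $h$ and $h_*$ depend continuously on the table. The analogies suggest that they do. The entropy of Anosov flows varies smoothly ([KKPW]), that of $C^\infty$ systems is upper semicontinuous ([Yo], [N]), and the statistical properties of the smooth invariant measure of a Sinai billiard are stable when the scatterers are moved or deformed ([DZ]). To our knowledge the question was open. We answer it in the negative for both entropies.

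\head{Theorem 1:} {\sl There is a constant $C_0$ with the following property. For every large integer $n$ there is a family of tables $P_{n,\delta}$, $0\le\delta\le\delta_n$, whose scatterers are discs with fixed centres and with radii affine in $\delta$, such that:

i) $h_*(P_{n,0})\le C_0$.

ii) $\lim_{\delta\to0+}h_*(P_{n,\delta})=\log\lambda_n$, where $\lambda_n\ge\sqrt{40n}$ is the positive root of $\lambda=(1+1/\lambda)^{40n}$.}

\medskip
For the flow one tangency is enough, so the jump takes place along a hypersurface in the space of tables.

\head{Theorem 2:} {\sl Let $P$ be any table. There is $c>0$ such that, for every small $\ve>0$, one can add three discs $A,B,C$ of radius $\ve$ to each period of $P$ and obtain a table $P^\ve$ with the following properties. For $Q$ near $P^\ve$, let $\Delta(Q)$ be the signed distance from $C$ to the line containing the shortest segment between $A$ and $B$, negative when the line cuts $C$. Then $\Delta(P^\ve)=0$, and for all $Q$ in a neighbourhood $U$ of $P^\ve$:

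i) $h(Q)\le c\log(1/\ve)$ if $\Delta(Q)\le0$.

ii) $h(Q)\ge 1/(6\ve)$ if $\Delta(Q)>0$.}

\medskip
In particular, continuity cannot be recovered by passing to generic families.

\head{Corollary:} There is a nonempty open set of continuous paths of tables along each of which $h$ is discontinuous.

\head{Proof:} Take $\ve$ with $c\log(1/\ve)<1/(6\ve)$. The paths in $U$ that start in $\{\Delta<0\}$ and end in $\{\Delta>0\}$ form an open set, which is nonempty because we can translate $C$. Along such a path $h$ takes values on both sides of an interval that it omits. \qed

\medskip
The size of the jumps is governed by periodic orbits.

\head{Definition 3:} A {\it grazing periodic orbit} is a periodic orbit $\ga$ of the flow with at least one graze. If in one period it has length $L$, $p$ bounces and $k$ grazes, we put
$$g(\ga)=\frac{k\log2}{L},\qquad g_*(\ga)=\log\lambda,\quad\text{where }\lambda>1\text{ and }\lambda^p=(1+1/\lambda)^k .$$
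We call $\ga$ {\it simple} if no point of the torus where it grazes is also a point where it bounces.

\medskip
Let $\overline h(Q)=\inf_U\sup_U h$, where $U$ runs over the neighbourhoods of $Q$, and define $\overline h_*$ in the same way. Suprema over the empty set are $0$.

\head{Theorem 3:} {\sl For every table $Q$, with $\ga$ running over its grazing periodic orbits,
$$\max\Big\{h(Q),\sup_{\ga\ \rm simple}g(\ga)\Big\}\le\overline h(Q)\le\max\Big\{h(Q),\sup_\ga g(\ga)\Big\}.$$
The same inequalities hold for $h_*$, $\overline h_*$ and $g_*$. In particular, they determine $\overline h(Q)$ and $\overline h_*(Q)$ when all grazing periodic orbits are simple.}

\medskip
Our last result says where the excess entropy goes. We regard invariant measures of the flows as measures on $(\R^2/\Z^2)\times S^1$.

\head{Theorem 4:} {\sl Let $Q_m\to Q$, and let $\nu_m$ be invariant probability measures for the flows of $Q_m$, converging to $\nu$. If $\liminf h_{\nu_m}>h(Q)$, then $\nu$ gives positive mass to a grazing periodic orbit of $Q$. In particular, $\nu$ is not a measure of maximal entropy.}

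\medskip
The mechanism is the following. Withdraw slightly, by suitable amounts, the scatterers grazed by a periodic orbit. A nearby trajectory can then either hit or miss each of them at each passage. This produces a horseshoe which shrinks to the periodic orbit without losing entropy. It remains to build tables in which such a horseshoe has more entropy than the whole limiting system.

Shrinking horseshoes are the classical obstruction to upper semicontinuity of entropy, going back to Misiurewicz ([Mi]); see also Yildiz's theorem on Lozi maps ([Yi]). The simultaneous birth of infinite families of billiard orbits at a tangency was described by Hansen ([H]).

We do not study lower semicontinuity here. Two questions are suggested by our results:

{\bf 1)} Can $h_*$ also jump along a hypersurface?

{\bf 2)} Is the upper bound of Theorem 3 attained when there are non-simple orbits?

\section{Entropy formulas for billiard maps and suspensions}

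The map $T$ is discontinuous, so the usual properties of topological entropy are not automatic. We use the following part of Theorem 2.3 of [BD].

\head{Theorem.} {\it For every table $Q$:

a) $h_*(Q)=\lim_{\eta\to0}\limsup_{n\to\infty}\frac1n\log r_n(\eta)$, where $r_n(\eta)$ is the largest cardinality of an $(n,\eta)$-separated subset of $M$ for $T$.

b) $h_\mu(T)\le h_*(Q)$ for every $T$-invariant Borel probability measure $\mu$.}

\medskip
Let $X$ be a subshift on a finite alphabet, with shift map $\sigma$, and let $\ell>0$ be continuous on $X$. We write $H_*(X)$ for the topological entropy of $X$ and $H(X,\ell)$ for that of its suspension flow with roof $\ell$. By the variational principle ([W]) and Abramov's formula,
$$H_*(X)=\sup_\mu h_\mu,\qquad H(X,\ell)=\sup_\mu\frac{h_\mu}{\int\ell\,d\mu},$$
where $\mu$ runs over the invariant probability measures. In particular $H(X,\ell)\le s$ whenever the pressure of $-s\ell$ is at most $0$. A tower or a suspension over a full shift, with height $r_i$ over the $i$-th symbol, has entropy equal to the root $s$ of $\sum_ie^{-sr_i}=1$.

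\section{Subshifts defined by marked trajectories}

Fix a table $Q$, with scatterers $O_a$. By finite horizon and compactness, there is $\tau_+$ such that every segment of length $\tau_+$ penetrates some scatterer to a depth bounded away from zero. So finite horizon is an open condition, and the same $\tau_+$ bounds the free flights of all nearby tables. Let $\tau_->0$ be a lower bound for the distances between scatterers in these tables.

A {\it marked trajectory} is a bi-infinite trajectory together with a choice of contacts $(p_i)_{i\in\Z}$, listed in order, which includes all the bounces. Each graze may be marked or not. Equivalently, it is a sequence of points $p_i\in\partial O_{a_i}$, with $a_{i+1}\ne a_i$, such that the segments $[p_i,p_{i+1}]$ avoid the interiors of the scatterers and their unit directions $v_i$ satisfy
\begin{equation}\label{refl}
\ip{v_i-v_{i-1}}{q-p_i}\le0\qquad\text{for all }q\in O_{a_i}.
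\end{equation}
Indeed, (\ref{refl}) says that $v_i-v_{i-1}$ is a non-negative multiple of the outward normal at $p_i$.

The {\it itinerary} is the sequence of pairs $(a_i,a_{i+1})$, each taken modulo $\Z^2$. These pairs lie in a finite alphabet, which can be chosen the same for all tables near $Q$. Let $\hS(Q)$ be the set of itineraries of marked trajectories. An itinerary is {\it complete} if all the contacts are marked. Let $\Sigma(Q)$ be the closure of the set of complete itineraries.

By Lemma A1 of the appendix, an itinerary $\om\in\hS(Q)$ determines its marked trajectory modulo $\Z^2$. So we may define
$$\psi_Q(\om)=(p_0,v_0)\in M,\qquad \ell_Q(\om)=|p_1-p_0| .$$

\head{Proposition 1.} {\it If $Q_m\to Q$, $\om_m\in\hS(Q_m)$ and $\om_m\to\om$, then $\om\in\hS(Q)$, $\psi_{Q_m}(\om_m)\to\psi_Q(\om)$ and $\ell_{Q_m}(\om_m)\to\ell_Q(\om)$. In particular, $\Sigma(Q)\subset\hS(Q)$ are subshifts on which $\psi_Q$ and $\ell_Q$ are continuous.}

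\head{Proof:} Translate the marked trajectories so that their points $p_0$ stay bounded. Every subsequence then has a further subsequence along which each $p_i$ converges. The conditions defining a marked trajectory are closed, so the limit is a marked trajectory of $Q$ with itinerary $\om$. By Lemma A1 it does not depend on the subsequence, modulo $\Z^2$. \qed

\medskip
The map $(\om,t)\mapsto(p_0+tv_0,v_0)$ is thus a continuous semiconjugacy from the suspension of $\hS(Q)$ to the billiard flow. We call an invariant probability measure on $\hS(Q)$ {\it regular} if almost every trajectory has no graze.

\head{Proposition 2.} {\it i) $h_*(Q)\le H_*(\Sigma(Q))$ and $h(Q)\le H(\Sigma(Q),\ell_Q)$.

ii) If $\mu$ is regular, then $h_\mu\le h_*(Q)$ and $h_\mu\le h(Q)\int\ell_Q\,d\mu$.}

\head{Proof:} i) If $\om$ is the complete itinerary of $x\in M$, then $T^jx=\psi_Q(\sigma^j\om)$ for all $j$. Since $\psi_Q$ is uniformly continuous, for each $\eta$ there is $r$ such that $(n,\eta)$-separated points have complete itineraries which differ somewhere in $[-r,n+r]$. Now apply part a) of the theorem of Section 2. The second inequality holds because the suspension of $\Sigma(Q)$ already maps onto the phase space of the flow.

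ii) On itineraries of trajectories without grazes, $\psi_Q$ is injective and conjugates $\sigma$ to $T$, and the semiconjugacy of flows is injective too. The claims follow from part b) of the same theorem, and from Abramov's formula and the variational principle for the flow. \qed

\section{Entropy near grazing periodic orbits}

Let $\ga$ be a grazing periodic orbit of $Q$, with $L,p,k$ as in Definition 3. We lift it to the plane and list its grazing times in order as $(s_j)_{j\in\Z}$, so that $s_{j+k}=s_j+L$. Let $X_\ga\subset\hS(Q)$ be the subshift of itineraries of all markings of $\ga$, with any marked contact taken as $p_0$. For $N\ge1$, let $X_{\ga,N}\subset X_\ga$ be the subshift given by the markings which include all the grazes with $j\in Nk\Z$.

\head{Lemma 1.} {\it We have $H_*(X_\ga)=g_*(\ga)$ and $H(X_\ga,\ell_Q)=g(\ga)$. As $N\to\infty$, $H_*(X_{\ga,N})\to g_*(\ga)$ and $H(X_{\ga,N},\ell_Q)\to g(\ga)$.}

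\head{Proof:} Cut $\ga$ into periods at one of its bounces. A period has $2^k$ markings, of which $\binom kj$ use $p+j$ symbols, and all have duration $L$. Itineraries determine markings, so $X_\ga$ is a tower over the full shift on $2^k$ symbols. Its two entropies are the roots of
$$e^{-ps}(1+e^{-s})^k=1\qquad\text{and}\qquad 2^ke^{-sL}=1 .$$
Cutting into blocks of $N$ periods shows that $X_{\ga,N}$ is an at most $N$-to-one factor of a similar tower. The equations become $e^{-(Np+1)s}(1+e^{-s})^{Nk-1}=1$ and $2^{Nk-1}e^{-sNL}=1$, whose roots converge to the previous ones. \qed

\head{Lemma 2.} {\it A table has at most countably many grazing periodic orbits. Every ergodic measure $\mu$ on $\hS(Q)$ is either regular or carried by some $X_\ga$.}

\head{Proof:} By Lemma A2, only countably many orbits of the flow have two or more grazes. This gives the first claim. If $\mu$ is not regular, then by ergodicity almost every trajectory has infinitely many grazes. So the ergodic probability measure that $\mu$ induces for the flow is carried by countably many orbits. It is therefore carried by a single orbit, which must be periodic. \qed

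\head{Lemma 3.} {\it Let $Q_m\to Q$, and let $\mu_m$ be invariant probability measures on $\hS(Q_m)$ converging to $\mu$. Then $\mu$ is carried by $\hS(Q)$, $h_\mu\ge\limsup h_{\mu_m}$, and $\int\ell_{Q_m}d\mu_m\to\int\ell_Q\,d\mu$. The measures induced by $\mu_m$ for the flows converge to the one induced by $\mu$.}

\head{Proof:} Entropy is upper semicontinuous on the invariant measures of a full shift. For the other claims, note that by Proposition 1 the set of pairs $(Q',\om)$ with $Q'\in\{Q,Q_1,Q_2,\dots\}$ and $\om\in\hS(Q')$ is compact. On this set $\int_0^{\ell}f(p_0+tv_0,v_0)\,dt$ is continuous for every continuous $f$. The set carries the measures $\delta_{Q_m}\times\mu_m$, which converge to $\delta_Q\times\mu$. \qed

\medskip
We now specify how far each grazed scatterer should be withdrawn. At a bounce time $b$ of $\ga$, let $K_b=2\kappa/\cos\varphi>0$, where $\kappa$ is the curvature of the scatterer and $\varphi$ is the angle of incidence. Fix $0<\eta<\min_bK_b/(2\tau_+)$ and put
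\begin{equation}\label{wdef}
w(t)=1+\eta\,(t-b)(b'-t)\qquad\text{between consecutive bounce times } b<b'.
\end{equation}
The number $w(s_j)$ depends only on the boundary point which is grazed, because that point determines the free flight tangent to it up to orientation.

\head{Lemma 4.} {\it Let $Q_m\to Q$. Let $\ga_m$ be closed polygons in the torus whose vertices lie on the scatterers of $Q_m$, obey the law of reflection and converge to the bounces of $\ga$. Let $d_{m,j}$ be the distance in $Q_m$ between the scatterer which $\ga$ grazes at time $s_j$ and the line containing the corresponding side of $\ga_m$. Suppose that $d_{m,j}/\delta_m\to w(s_j)$ for all $j$, for some positive numbers $\delta_m\to0$. Then
$$\liminf h_*(Q_m)\ge g_*(\ga)\qquad\text{and}\qquad\liminf h(Q_m)\ge g(\ga).$$}

This lemma contains the construction of the horseshoe, and its proof occupies Section 6.

\section{Proofs of the main results}

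We begin with the general statements, since Theorem 1 uses Theorem 3.

\head{Proof of Theorem 3:} Let $G=\max\{h(Q),\sup_\ga g(\ga)\}$. By Proposition 2 ii), Lemmas 1 and 2, and ergodic decomposition, $h_\mu\le G\int\ell_Q\,d\mu$ for every invariant $\mu$ on $\hS(Q)$. Let $Q_m\to Q$. By Proposition 2 i) there are measures $\mu_m$ on $\hS(Q_m)$ with
$$h_{\mu_m}\Big/\int\ell_{Q_m}d\mu_m\ge h(Q_m)-1/m .$$
Applying Lemma 3 to convergent subsequences gives $\limsup h(Q_m)\le G$.

For the lower bound, $\overline h(Q)\ge h(Q)$ by definition. Let $\ga$ be simple. Around each of its finitely many grazing points choose a short boundary arc, so that the arcs are disjoint and contain no bounce of $\ga$. Using a fixed cutoff function on each arc, translate the part near the grazing point inwards by $\delta\,w(s_j)$. For small $\delta$ this gives tables which converge to $Q$ as $\delta\to0$. Lemma 4, with $\ga_m=\ga$, yields $\overline h(Q)\ge g(\ga)$.

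The proof for $h_*$ is the same, with $\ell$ replaced by $1$. \qed

\head{Proof of Theorem 4:} Each $\nu_m$ is the suspension of an invariant measure of the billiard map. Taking complete itineraries, we get a measure $\mu_m$ on $\hS(Q_m)$ which induces $\nu_m$ and satisfies $h_{\nu_m}=h_{\mu_m}/\int\ell_{Q_m}d\mu_m$. Let $\mu$ be a limit point of the $\mu_m$. By Lemma 3, $\mu$ induces $\nu$ and $h_\mu>h(Q)\int\ell_Q\,d\mu$.

By Proposition 2 ii), $\mu$ is not regular. By Lemma 2, $\mu(X_\ga)>0$ for some $\ga$, and so $\nu(\ga)>0$. Finally, $h(Q)>0$ by [S], so $h_\nu\le(1-\nu(\ga))h(Q)<h(Q)$. \qed

\head{Proof of Theorem 1:} Let $\Gamma$ be the lattice generated by $(2.2,\,0)$ and $(1.1,\,2)$. Place discs of radius $1$ at the points of $(0,1)+\Gamma$, and discs of radius $0.1$ at the points $(0.55+44ni,\,2j)$, $i,j\in\Z$.

These discs are disjoint. Indeed, the shortest vectors of $\Gamma$ are $\pm(2.2,\,0)$, and the centre of a small disc is at distance at least $\sqrt{1+0.55^2}>1.1$ from the centre of any large one. The configuration is invariant under $44n\Z^2$. Rescaling does not affect $h_*$, so we keep these coordinates, and call the configuration $P_{n,0}$.

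A line which avoids the interiors of the large discs cannot be dense modulo $\Gamma$, so it is parallel to a primitive vector $v\in\Gamma$. The centres lie on lines parallel to $v$ with spacing $4.4/|v|$, and this must be at least $2$. Hence $v=\pm(2.2,\,0)$, and the line is one of the lines $y=2j$. These pass through centres of small discs, so $P_{n,0}$ has finite horizon.

We claim that there is $\Lambda\ge2$ such that every segment of length $\Lambda$ avoiding the interiors of the large discs lies on a line $y=2j$. Otherwise, there are arbitrarily long exceptions. After translations by $\Gamma$, a subsequence of them converges to the line $y=0$. Such a segment eventually contains the graph of a small affine function $u$ on $[0,\,2.2]$. The discs centred at $(0,1)$, $(1.1,-1)$ and $(2.2,\,1)$ force
$$u(0)\le0,\qquad u(1.1)\ge0,\qquad u(2.2)\le0 .$$
Thus $u=0$, a contradiction.

Each line $y=2j$ touches a large disc at every $x\in1.1\,\Z$. So consecutive contacts of any trajectory are at distance at most $\Lambda$. Let $D$ bound the number of discs within distance $\Lambda$ of a given one. Neither $\Lambda$ nor $D$ depends on $n$. In a complete itinerary each symbol has at most $D$ successors, so Proposition 2 i) gives $h_*(P_{n,0})\le\log D=:C_0$.

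Let $\ga$ be the orbit which runs back and forth along $y=0$ between two consecutive small discs. It has $p=2$ and $k=80n$, so $g_*(\ga)=\log\lambda_n$. From $\lambda_n\ge 40n/\lambda_n$ we get $\lambda_n\ge\sqrt{40n}$. Each disc grazed by $\ga$ is touched by it at just one point. Define $P_{n,\delta}$ by giving the disc grazed at time $s_j$, and its translates by $44n\Z^2$, the radius $1-\delta w(s_j)$. By Lemma 4,
$$\liminf_{\delta\to0+}h_*(P_{n,\delta})\ge\log\lambda_n .$$

For the reverse inequality we use Theorem 3. A periodic orbit with a flight on a line $y=2j$ stays on that line, and has the same $p$ and $k$ as $\ga$. Any other periodic orbit has flights shorter than $\Lambda$, so it has $k/p\le D$. Now $g_*$ is an increasing function of $k/p$. So for $40n\ge D^2$ we obtain $\overline h_*(P_{n,0})\le\log\lambda_n$. \qed

\head{Proof of Theorem 2:} Choose a point $z$ and $\rho>0$ such that the disc of radius $3\rho$ about $z$ is disjoint from its translates and from the scatterers of $P$, and such that these scatterers are more than $2\rho$ apart. The {\it model cluster} consists of three unit discs $A,B,C$, centred respectively at
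$$(-3,0),\qquad(3,0),\qquad(0,1).$$
For $\ve<\rho/5$, we obtain $P^\ve$ by scaling this cluster by $\ve$ and placing a copy at each point of $z+\Z^2$. Clearly $\Delta(P^\ve)=0$.

The orbit $\ga$ running along the axis between $A$ and $B$ has $L=8\ve$ and $k=2$, both grazes being at the same point of $C$. So $g(\ga)=(\log 2)/(4\ve)>1/(6\ve)$. Let $Q_m\to P^\ve$ with $\Delta(Q_m)>0$. Lemma 4 applies, with $\ga_m$ the shortest segment between $A$ and $B$ traversed in both directions, and $\delta_m=\Delta(Q_m)/w(s_0)$. Thus $h(Q_m)>1/(6\ve)$ for large $m$. Since the sequence was arbitrary, ii) holds in a neighbourhood of $P^\ve$.

We turn to i). Let $Q$ be close to $P^\ve$, with $\Delta(Q)\le0$. Rescale one cluster by $1/\ve$. Choose coordinates in which it is close to the model and the $x$-axis contains the shortest segment between $A$ and $B$. Let $q=(x_0,y_0)$ be the lowest point of $C$, so that $y_0\le0$.

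Consider a piece of trajectory $(x(t),y(t))$ which begins and ends with a contact, and all of whose contacts are with this cluster. It has two properties.

\smallskip
(a) {\it It meets the line $x=x_0$ only at points with $y\le y_0$.} In the model, a free segment joining two of the discs does not meet the half-line $\{x=0,\ y\ge1\}$. Indeed, the points with $1\le y<2$ are interior to $C$, those with $y>2$ are higher than all three discs, and $(0,2)$ is not visible from $A$ or $B$. By compactness, in nearby clusters such segments avoid $\{x=x_0,\ y\ge1\}$. The points of the line with $y_0<y\le1$ are interior to $C$.

\smallskip
(b) {\it At a bounce on $A$ or $B$ which has $y<0$ and is not an endpoint of the piece, $y'$ strictly decreases.} Take a bounce on $A$. The previous and next contacts are on $B\cup C$, which lies to the right of $A$. So the outward normal points to the right. On that side of $A$ the height increases with the angle of the normal, and vanishes when the normal is horizontal. Hence the normal has negative vertical component. The case of $B$ is symmetric.

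\smallskip
It follows that the piecewise affine function $f(t)=\max\{0,y_0-y(t)\}$ is convex. Where $f>0$ the only contacts are with $A$ and $B$, and (b) applies. Where $f=0$ it has a minimum. So the set $I=\{t: y(t)\ge y_0\}$ is an interval, possibly empty, and all contacts with $C$ occur during $I$.

Suppose first that the trajectory does not meet the line $x=x_0$ in the interior of $I$. Then during $I$ it avoids one of $A$ and $B$. Suppose next that it does meet the line there. By (a) it does so at $q$, where $y$ has a local minimum. The normal at $q$ points downwards, so this is a horizontal graze. If $y_0=0$, the whole piece runs along the axis. If $y_0<0$, then (b) shows that $y<y_0$ just before and just after this horizontal flight, so $C$ is met only once.

Thus, apart from pieces running along the axis, the list of contacts splits into at most three blocks, each involving at most two scatterers. In such a block the scatterers alternate. Hence the number of possible lists of $n$ consecutive contacts with one cluster is at most $Kn^2$, for an absolute constant $K$.

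Now return to the original scale. Call each cluster, and each of the other scatterers, an {\it object}. Split a finite list of consecutive contacts into {\it visits}, that is, maximal runs of contacts with one object. A visit with $n$ contacts lasts at least $\ve(n-1)$, because the discs of the model are more than $1$ apart. The flight between two visits lasts at least $\rho$. It leads to one of at most $D$ objects, where $D$ depends only on $P$, since the horizon of $P$ bounds its length.

Therefore the sum, over all words of $\Sigma(Q)$, of $\exp(-s\cdot\text{least duration})$ is finite provided that
$$Z(s):=De^{-s\rho}\sum_{n\ge1}Kn^2e^{-s\ve(n-1)}<1 .$$
In that case the pressure of $-s\ell_Q$ on $\Sigma(Q)$ is at most $0$, and $h(Q)\le s$ by Proposition 2 i). For $s\ge1$ and $\ve\le1$ we have $Z(s)\le16DKe^{-s\rho}\ve^{-3}$. Taking $s=(4/\rho)\log(1/\ve)$ gives $Z(s)\le16DK\ve<1$ for small $\ve$. This proves i), with $c=4/\rho$. \qed

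\section{Proof of Lemma 4}

Fix $N$. We will show that, for large $m$,
\begin{equation}\label{goal}
\text{every }\om\in X_{\ga,N}\text{ is the itinerary of a trajectory of }Q_m\text{ without grazes.}
\end{equation}
This suffices. Indeed, all invariant measures on $X_{\ga,N}$ are then regular for $Q_m$, so Proposition 2 ii) gives
$$h_*(Q_m)\ge H_*(X_{\ga,N}),\qquad h(Q_m)\ge H(X_{\ga,N},\ell_{Q_m}).$$
By Proposition 1, $\ell_{Q_m}\to\ell_Q$ uniformly on $X_{\ga,N}$. We conclude by letting $m\to\infty$, then $N\to\infty$, and using Lemma 1.

\smallskip
{\it Coordinates.} Choose a unit normal field along $\ga$ which is constant on each flight and is reflected, like the velocity, at each bounce. Do the same along $\ga_m$. On each side of $\ga_m$ use Cartesian coordinates $(t,u)$, where $t$ is arclength and $u$ is the normal displacement. Angles are measured from the $t$-axis towards the $u$-axis.

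Let $O_j$ be the scatterer of $Q_m$ corresponding to the graze at time $s_j$, and let $\xi_j=\pm1$ be the sign of $u$ on it. Its point nearest to the axis is $(s_{m,j},\xi_jd_{m,j})$, with $s_{m,j}\to s_j$. Since its curvature is bounded below, there is $c_1>0$ such that
\begin{equation}\label{parab}
O_j\subset\{\xi_ju\ge d_{m,j}+c_1(t-s_{m,j})^2\}.
\end{equation}
For small $\theta$, the nearby point of $\partial O_j$ where the tangent has angle $\theta$ is
\begin{equation}\label{qj}
q_j(\theta)=\big(s_{m,j}+O(\theta),\ \xi_jd_{m,j}+O(\theta^2)\big).
\end{equation}

{\it Joining two scatterers.} By a {\it ray} we mean a polygonal line close to a piece of $\ga_m$, which reflects near its vertices and ignores the grazed scatterers. Along each side, a ray is the graph of an affine function $u(t)$. Reflection at a vertex sends this affine function to the next one. This map fixes $0$ and is $C^2$ near $0$, with bounds uniform in $m$.

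By the mirror equation ([CM], Chapter 3), its derivative at $0$ converges to the following rule, where $b$ is the bounce time:
\begin{equation}\label{jac}
J(b+)=J(b-),\qquad J'(b+)-J'(b-)=K_bJ(b).
\end{equation}
A function which is affine between bounce times and satisfies (\ref{jac}) is called a {\it Jacobi field}.

Let $i<j\le i+Nk$. By Lemma A3 i) there is a unique Jacobi field $J_{ij}$ on $[s_i,s_j]$ with
$$J_{ij}(s_i)=\xi_iw(s_i),\qquad J_{ij}(s_j)=\xi_jw(s_j).$$
Up to periodicity there are finitely many such pairs $(i,j)$, so all the estimates below are uniform in them. Fix $R$ larger than all the slopes $|J'_{ij}|$.

By Lemma A3 i) and the inverse function theorem, two points near $(s_i,0)$ and $(s_j,0)$ are joined by a unique ray, which depends continuously on them. This ray lies on $\ga_m$ when both normal displacements vanish. Now let $|\theta_i|,|\theta_j|\le R\delta_m$. By (\ref{qj}), the normal displacement of $q_j(\theta_j)$ is $\delta_m(\xi_jw(s_j)+o(1))$, and similarly for $i$. So along each side the ray from $q_i(\theta_i)$ to $q_j(\theta_j)$ satisfies
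\begin{equation}\label{ray}
u=\delta_m\big(J_{ij}+o(1)\big),\qquad u'=\delta_m\big(J'_{ij}+o(1)\big)
\end{equation}
as $m\to\infty$, uniformly in $\theta_i$ and $\theta_j$.

\smallskip
{\it The law of reflection.} Let $S\supset Nk\Z$ be the set of indices of the grazes marked in $\om$. Given $\theta\in[-R\delta_m,R\delta_m]^S$, join the consecutive points $q_j(\theta_j)$, $j\in S$, by rays. Let $\alpha_j^-$ and $\alpha_j^+$ be the angles of the rays arriving at and leaving $q_j(\theta_j)$. By (\ref{ray}), for large $m$ the map
$$\theta\longmapsto\Big(\frac{\alpha_j^-+\alpha_j^+}2\Big)_{j\in S}$$
sends this cube into itself. It is continuous in the product topology, so by the Schauder--Tychonoff theorem it has a fixed point $\theta$. We show that the corresponding polygonal line is the required trajectory.

Let $i<j<l$ be consecutive elements of $S$. Lemma A3 ii), applied to $\xi_jJ_{ij}$ and $\xi_jJ_{jl}$, gives
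$$\xi_jJ'_{ij}(s_j)>w'(s_j)>\xi_jJ'_{jl}(s_j).$$
By (\ref{ray}), $\xi_j(\alpha_j^--\alpha_j^+)>0$ for large $m$. At the fixed point this means
$$\xi_j(\alpha_j^--\theta_j)=\xi_j(\theta_j-\alpha_j^+)>0 .$$
So the line reaches $O_j$ from outside at a positive angle with the tangent, and leaves it at the same angle. This is a bounce.

\smallskip
{\it No other contacts.} Let $i<j$ be consecutive in $S$, and let $i<r<j$. By Lemma A3 ii), $|J_{ij}(s_r)|<w(s_r)$. So by (\ref{ray}) there is $c_2>0$ such that, on the side passing $O_r$,
$$\xi_ru(t)\le d_{m,r}-c_2\delta_m+R\delta_m|t-s_{m,r}| .$$
The last term is at most $c_1(t-s_{m,r})^2+R^2\delta_m^2/(4c_1)$. By (\ref{parab}), the ray misses $O_r$ for large $m$.

Each segment of our line meets the scatterers at its two ends only at those ends, by convexity. All the remaining scatterers are at positive distance from the corresponding segment of $\ga$, so they are missed as well. None of the lower bounds imposed on $m$ depends on $S$. This proves (\ref{goal}). \qed

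\section{Appendix: Convexity estimates for trajectories}

We collect here three elementary facts. The first two are versions of standard properties of dispersing billiards (compare [St], [Mo] and [CM]). We include proofs because we need them in the presence of grazes.

Let $p_i,p_i'\in O_{a_i}$, $0\le i\le n$, be two sequences, with $a_{i+1}\ne a_i$, which satisfy (\ref{refl}) for $0<i<n$. Put $d_i=p_i'-p_i$ and $e_i=v_i'-v_i$. Applying (\ref{refl}) to each sequence gives
\begin{equation}\label{two}
\ip{v_i-v_{i-1}}{d_i}\le0\le\ip{v'_i-v'_{i-1}}{d_i},
\end{equation}
so $\ip{e_i-e_{i-1}}{d_i}\ge0$. If $l_i$ and $l_i'$ are the lengths of the $i$-th segments, then
$$\ip{e_i}{d_{i+1}-d_i}=\ip{v_i'-v_i}{l_i'v_i'-l_iv_i}=\tfrac12(l_i+l_i')|e_i|^2 .$$
Adding these relations, we obtain
\begin{equation}\label{mono}
\tau_-\sum_{i=0}^{n-1}|e_i|^2\le\ip{e_{n-1}}{d_n}-\ip{e_0}{d_0}.
\end{equation}

\head{Lemma A1.} {\it Two marked trajectories with the same sequence of scatterers $(O_{a_i})_{i\in\Z}$ coincide.}

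\head{Proof:} Apply (\ref{mono}) between the indices $-n$ and $n$. The right side is bounded, so $e_i\to0$ as $|i|\to\infty$. The right side then tends to $0$, so all the $e_i$ vanish. At a bounce, (\ref{two}) now shows that $p_i'$ lies on the tangent line at $p_i$, so $p_i'=p_i$ by strict convexity. Hence the trajectories coincide. So do the marked grazes, since a tangent line touches a scatterer only once. \qed

\head{Lemma A2.} {\it Modulo $\Z^2$, there are only finitely many pieces of trajectory of bounded positive length which begin and end with a graze.}

\head{Proof:} Otherwise, by compactness, there are two distinct such pieces which have the same list of scatterers $O_{a_0},\dots,O_{a_n}$ and are as close as we wish. The vectors $v_0$ and $v_0'$ are the tangents at the ends of a short convex arc with chord $d_0$. So $d_0$ is parallel to a direction between them, while $e_0$ is orthogonal to their bisector. Hence
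$$|\ip{e_0}{d_0}|\le\tfrac12|d_0|\,|e_0|^2,\qquad\text{and likewise}\qquad|\ip{e_{n-1}}{d_n}|\le\tfrac12|d_n|\,|e_{n-1}|^2 .$$
If $|d_0|,|d_n|<\tau_-$, then (\ref{mono}) forces all the $e_i$ to vanish. By strict convexity $p_0=p_0'$, and the two pieces coincide, a contradiction. \qed

\head{Lemma A3.} {\it Let $s<s'$ be grazing times of $\ga$, and let $w$ be given by (\ref{wdef}).

i) There is a unique Jacobi field on $[s,s']$ with prescribed values at $s$ and $s'$.

ii) If a Jacobi field $J$ satisfies $J\le w$ at $s$ and $s'$, then $J<w$ on $(s,s')$. Moreover, $J'(s)<w'(s)$ if $J(s)=w(s)$, and $J'(s')>w'(s')$ if $J(s')=w(s')$.}

\head{Proof:} Jacobi fields form a two-dimensional space. Since $K_b>0$, the function $|J|$ is convex, so a field vanishing at both ends is zero. This proves i).

For ii), suppose that $J/w$ attains a positive maximum $\beta$ over $[s,s']$ at an interior point $t$. Then $\beta w-J$ is non-negative and vanishes at $t$. This function is strictly concave between bounce times, so $t$ is a bounce time. There $J(t)=\beta$, and the derivative of $\beta w-J$ jumps by at most $\beta(2\eta\tau_+-K_t)<0$. This is impossible at a minimum.

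Hence $J<w$ on $(s,s')$. The function $w-J$ is non-negative and strictly concave near each endpoint. Where it vanishes at an endpoint, its inward derivative is therefore positive. \qed

\vskip .2in
\noindent{\bf References}
\vskip .1in

[BCD] Baladi, V., Carrand, J. and Demers, M. - Measure of maximal entropy for finite horizon Sinai billiard flows - Ann. H. Lebesgue 7, 2024.

[BD] Baladi, V. and Demers, M. - On the measure of maximal entropy for finite horizon Sinai billiard maps - J. Amer. Math. Soc. 33, p. 381-449, 2020.

[BFK] Burago, D., Ferleger, S. and Kononenko, A. - Topological entropy of semi-dispersing billiards - Ergodic Theory Dynam. Systems 18, p. 791-805, 1998.

[C] Chernov, N. - Topological entropy and periodic points of two-dimensional hyperbolic billiards - Funct. Anal. Appl. 25, p. 39-45, 1991.

[CM] Chernov, N. and Markarian, R. - Chaotic billiards - Mathematical Surveys and Monographs 127, AMS, 2006.

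[DZ] Demers, M. and Zhang, H.-K. - A functional analytic approach to perturbations of the Lorentz gas - Comm. Math. Phys. 324, p. 767-830, 2013.

[H] Hansen, K.T. - Symbolic dynamics II. Bifurcations in billiards and smooth potentials - Nonlinearity 6, 1993.

[KKPW] Katok, A., Knieper, G., Pollicott, M. and Weiss, H. - Differentiability and analyticity of topological entropy for Anosov and geodesic flows - Invent. Math. 98, p. 581-597, 1989.

[Mi] Misiurewicz, M. - On non-continuity of topological entropy - Bull. Acad. Polon. Sci. 19, p. 319-320, 1971.

[Mo] Morita, T. - The symbolic representation of billiards without boundary condition - Trans. Amer. Math. Soc. 325, p. 819-828, 1991.

[N] Newhouse, S. - Continuity properties of entropy - Ann. of Math. 129, p. 215-235, 1989.

[S] Sinai, Ya.G. - Dynamical systems with elastic reflections - Russian Math. Surveys 25, p. 137-189, 1970.

[St] Stojanov, L. - An estimate from above of the number of periodic orbits for semi-dispersed billiards - Comm. Math. Phys. 124, p. 217-227, 1989.

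[W] Walters, P. - An introduction to ergodic theory - Graduate Texts in Mathematics 79, Springer, 1982.

[Yi] Yildiz, I.B. - Discontinuity of topological entropy for Lozi maps - Ergodic Theory Dynam. Systems 32, p. 1783-1800, 2012.

[Yo] Yomdin, Y. - Volume growth and entropy - Israel J. Math. 57, p. 285-300, 1987.

\end{document}
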